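\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathbb H}
\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sing}{Sing}

\title[Braid monodromy type of algebraic curves]{The Braid Monodromy Type Problem for Algebraic Curves is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

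\begin{document}

\begin{abstract}
We prove that no algorithm decides whether two complex algebraic plane curves, given by their equations, have the same braid monodromy type, or whether they are isotopic. We also prove that, in a certain fixed degree, no algorithm decides whether a factorization of the full twist comes from an algebraic curve.
\end{abstract}

\maketitle

\section*{Introduction}

Kulikov and Teicher asked for an algorithm which tells whether two braid monodromy factorizations have the same type \cite[Problem 2]{KT}. We show that there is none, even if both factorizations come from algebraic curves whose equations are known.

The question belongs to the topology of algebraic curves. A generic projection of a reduced curve $C\subset\PP^2$ of degree $n$ expresses the full twist $\Delta^2\in B_n$ as a product of local braids. The class of this factorization under Hurwitz moves and simultaneous conjugation is the \emph{braid monodromy type} (BMT) of $C$. It is constant in equisingular families, and it determines $C$ up to isotopy \cite{KT,Car,KK}. Moishezon showed that many factorizations with the right local factors come from no algebraic curve \cite{Mo}. In \cite[\S7]{Te} Teicher asked how to compare two factorizations, how to recognize the algebraic ones, and whether the BMT determines the deformation type.

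Liberman and Teicher proved that Hurwitz equivalence of $\Delta^2$-factorizations is undecidable in $B_n$ for $n\ge5$ \cite{LT}, by a reduction from the word problem \cite{Nov,Boo}. Their factorizations do not come from curves. On the positive side, there is a criterion for quasipositive factorizations of $3$-braids \cite{Or}, and there are computable invariants which distinguish certain Galois conjugate curves \cite{ACC}. Algebraic curves present a special difficulty: they have only finitely many types in each degree, and deformation equivalence between them is decidable. A reduction from the word problem must therefore produce isotopies between algebraic curves which cannot be made through algebraic curves.

To each word $a$ in a finitely presented group we attach two Galois conjugate plane curves $C_a^+$ and $C_a^-$. If $a=1$, they have the same BMT. If $a\ne1$, no homeomorphism of $\PP^2$ takes one to the other (Theorem \ref{main}). The same construction shows that algebraicity of a factorization is undecidable in a fixed degree (Theorem \ref{main2}). Our curves are reducible and have singularities worse than cusps, so we do not settle the problem for algebraic \emph{cuspidal} curves, which were the main concern of \cite{KT}.

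Each of our curves has two parts, which pass through the same finite set $Z$ on a line. The first part moves in an algebraic family, and the points of $Z$ move with it. The second part is rigid, and can follow this motion topologically only if the braid traced by $Z$ is trivial. The first parts of $C_a^+$ and $C_a^-$ are joined by a path with trivial braid exactly when $a=1$.

The use of one part to restrict the motions of the other goes back to the direct sums of \cite{LT}. Several other ideas are borrowed. Toledo \cite{To} obtained exotic fundamental groups by deleting totally geodesic divisors from arithmetic quotients. Our chains of complex geodesics resemble the necklaces of \cite{GLT}, and Lemma \ref{lattice} is an argument of Klein combination type. The parity used in Theorem \ref{equiv} is a linking invariant in the spirit of \cite{AFG}. For earlier universality theorems in algebraic geometry, see \cite{Mn,KaKo}.

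Section 1 collects definitions and known results. In Section 2 we turn the word problem into a question about a copy of $\C^*$ in an algebraic surface. In Section 3 we lift loops from that surface to a space of polynomial maps. In Section 4 we construct the curves and determine when two of them are equivalent. Section 5 contains the undecidability theorems.

\section{Preliminaries}

A \emph{Hurwitz move} replaces two consecutive entries $b,b'$ of a tuple in $B_n$ by $b',\,b'^{-1}bb'$. The \emph{type} of a tuple is its class under the equivalence generated by Hurwitz moves and simultaneous conjugation.

Let $(x,y)$ be affine coordinates on the complex projective plane $\PP^2$. We write $\ell=\C\cup\{\infty\}$ for the line $y=0$, and $\ell_\infty$ for the line at infinity. Let $O$ be the common point of the vertical lines. Projection from $O$ makes $\PP^2\setminus O$ a line bundle over $\ell$. The word \emph{fiber} refers to this bundle whenever plane curves are discussed.

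\begin{defn}
A \emph{topological curve} of degree $n$ is a continuous family of effective divisors of degree $n$ on the fibers, with only finitely many multiple points. These are its \emph{critical points}. It is a \emph{Hurwitz curve} if it is complex analytic near its critical points, and elsewhere is locally the graph of a $C^1$ section.
\end{defn}

The braid monodromy of a topological curve gives a factorization of $\Delta^2\in B_n$ with one factor for each critical point. If a fiber contains several critical points, the braid around it is a product of commuting braids supported near these points, and we list them separately. The type of this factorization is the \emph{type of the curve}.

\begin{lem}\label{constant}
In a continuous family $C_t$ of topological curves whose critical points form finitely many continuous paths, distinct at each time, the type is constant.
\end{lem}

\begin{proof}
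Fix $t_0$ and choose small disjoint discs around the critical values of $C_{t_0}$. Over each disc, enclose $C_{t_0}$ in disjoint tubes, one for each point of the curve in the central fiber. For $t$ near $t_0$ these tubes still enclose $C_t$, and each contains at most one critical point. The factor of a critical point is the braid in its tube over the boundary of the disc. Neither this braid nor the monodromy outside the discs changes with $t$.
\end{proof}

We call $O$ \emph{admissible} for a reduced algebraic curve $C$ if it lies neither on $C$, nor on an inflectional tangent, nor on a tangent to a branch at a singular point. A general point is admissible. Applying Lemma \ref{constant} to a small motion of $O$, we see that for admissible $O$ the type of $C$ is its BMT.

\begin{thm}[\cite{KT}, \cite{Car}, {\cite[\S3]{KK}}]\label{isotopy}
Two Hurwitz curves of the same type are related by an isotopy of $\PP^2$ through homeomorphisms.
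\end{thm}

We also use three classical facts.

\begin{thm}\label{classical}\hfill
\begin{enumerate}
\item \textup{(Zariski)} Let $f$ be a polynomial of degree $n$ on $\C^N$, and let $\Lambda$ be a line on which $f$ has $n$ distinct zeros. Then $\pi_1(\Lambda\setminus\{f=0\})\to\pi_1(\C^N\setminus\{f=0\})$ is onto.
\item \textup{(Nori \cite[Lemma 1.5]{No})} If $X\to Y$ is a smooth surjective morphism of smooth connected varieties with connected fibers, then for a general fiber $X_y$ the sequence $\pi_1(X_y)\to\pi_1(X)\to\pi_1(Y)\to1$ is exact.
\item \textup{(Belyi \cite{Be})} Given a finite set $Z\subset\Qb$, one can compute a nonconstant polynomial $g\in\Q[x]$ which maps $Z$, and all zeros of $g'$, into $\{0,1\}$.
\end{enumerate}
\end{thm}

\subsection{Effective Constructions}
We regard $\Qb$ as a subfield of $\C$. For semialgebraic sets with algebraic coefficients we use the standard algorithms for quantifier elimination, cylindrical decomposition and triangulation \cite{BPR}. They compute connected components, presentations of fundamental groups, words for given loops, and the braid monodromy of a semialgebraic topological curve. In an algebraic family over $\Qb$ they find a dense Zariski open set on which a given finite set of points varies without collisions. Finally, the isomorphisms between two finitely presented groups which send one given element to another can be enumerated.

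\section{Complex Geodesics and the Word Problem}

\begin{defn}
A \emph{marked surface} consists of a smooth connected projective surface $\bar S$, a reduced curve $D\subset\bar S$, and a smooth rational curve $E\subset\bar S$, identified with $\C\cup\{\infty\}$, such that $E\cap D=\{0,\infty\}$. We put $S=\bar S\setminus D$ and $E^*=E\setminus D=\C^*$. We denote by $\tau\in\pi_1(S)$ the image of the positive generator of $\pi_1(E^*)$.
\end{defn}

\begin{thm}\label{seed}
There is an algorithm which, given a finite presentation of a group $G$ and one of its generators $s$, produces a marked surface over $\Qb$ admitting an injective homomorphism $G\to\pi_1(S)$ with $s\mapsto\tau$.
\end{thm}

The proof needs two lemmas. Let $\B\subset\PP^2$ be a ball with its complex hyperbolic metric (see \cite{Go}). By a \emph{geodesic} we mean a nonempty intersection of $\B$ with a complex line. A \emph{configuration} is a finite set $\cL$ of geodesics, no two of whose closures meet on $\partial\B$. Let $P$ be the set of their intersection points. We write $\B(\cL)$ for the blow-up of $\B$ at $P$ with the strict transforms of the geodesics removed.

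\begin{lem}\label{circuit}
There are a configuration $\cL$ and an isomorphism $G\cong\pi_1(\B(\cL))$ taking $s$ to a meridian of a geodesic which passes through a double point of $\cL$. Each geodesic of $\cL$ contains at most one point of multiplicity greater than two.
\end{lem}

\begin{proof}
\emph{Coordinates.} Realize $\B$ as $\{(z,w):\re w>|z|^2\}$, and put $v=\im w$ and $\rho=\re w-|z|^2$. Then $\B=\HH\times(0,\infty)$, where $\HH=\C\times\R$ has coordinates $(z,v)$. The geodesic with \emph{center} $(a,t)\in\HH$ and \emph{radius} $r$ is
$$w=2\bar az+r^2-|a|^2+it.$$
It is the graph of $\rho=r^2-|z-a|^2$ over the interior of the flat disc
$$\{(z,\ t+2\im(\bar az)) : |z-a|\le r\}\subset\HH,$$
which we call its \emph{shadow}. All our radii will be at most $\sqrt2$, so the contractible region $\rho>2$ can serve as a base point.

Call a straight line in $\HH$ \emph{horizontal} if $dv=2\im(\bar z\,dz)$ along it. The horizontal lines through the center of a shadow are the prolongations of its radii. We shall use the following observation.

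\smallskip
$(*)$ \emph{If the centers of two geodesics lie on a horizontal line, and their circles $|z-a|=r$ cross, then the geodesics meet in $\B$ and the shadows meet in a segment of that line.}
\smallskip

Indeed, rotations of $z$ and the automorphisms $(z,w)\mapsto(z+b,\,w+2\bar bz+|b|^2+ic)$ reduce this to the case where both centers have real $a$ and $t=0$. In that case it is read off from the equations.

\emph{Stars.} Let $a_1,\dots,a_n$ be the $n$-th roots of unity in cyclic order, $n\ge2$. A \emph{star} consists of the geodesics $w=2\bar a_jz+1$, or of their translates in the direction $v$. They meet at the vertex $p=(0,1)$. At a common point of two shadows with $z\ne0$, the numbers $\bar a_jz$ and $\bar a_lz$ are distinct, with equal moduli and equal imaginary parts. One of them therefore has negative real part. Since $|z|^2\le1+2\re(\bar a_jz)$ on the $j$-th shadow, the shadows overlap only where $|z|\le1$. The part of each shadow where $|z|>1$ is connected.

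Let $x_j$ be the positive meridian of the $j$-th geodesic which descends in the $\rho$-direction at $z=2a_j$. The slope $(w-1)/z$ makes $\B(\text{star})$ a disc bundle over $\PP^1\setminus\{2\bar a_1,\dots,2\bar a_n\}$. It has modulus greater than $2$ where $\rho>2$, and it sends $x_j$ to a loop approaching $2\bar a_j$ radially from outside. With the appropriate direction of numbering we get
\begin{equation}\label{star}
\pi_1(\B(\text{star}))=\langle x_1,\dots,x_n\mid x_1\cdots x_n=1\rangle .
\end{equation}
For the same reason any two intersecting geodesics give the group $\langle x_1,x_2\mid x_1x_2=1\rangle$. This group is abelian, so here the choice of meridians is immaterial.

\emph{Wires.} We may assume that every relator has length at least two, and that $tt^{-1}$ is a relator for every generator $t$. Take one star for each relator, label its geodesics by the letters of the relator, and place the stars far apart. For each generator $t$, list the geodesics labelled $t^{\pm1}$. We shall join each of them to the next one in the list.

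The union of the shadows of a star is compact and star-shaped, so the complement of all shadows in $\HH$ is connected. Choose disjoint arcs in this complement making the required connections, each beginning and ending by prolonging a radius of a shadow at a boundary point with $|z|>1$. Any path can be approximated, with fixed ends, by a polygonal path with horizontal edges, since going around a small square in the $z$-plane changes $v$ by any prescribed small amount. After erasing loops we may thus assume that our arcs are embedded and polygonal, with horizontal edges.

At each corner center a geodesic of small radius. Its shadow meets the arcs in two radii. What is left of the arcs is a union of disjoint horizontal segments. On each segment choose equally spaced points, including both ends, with spacing $\delta$ in the $z$-plane, and center at each of them a geodesic of radius $2\delta/3$. For small $\delta$, observation $(*)$ shows that consecutive geodesics along an arc intersect and that their shadows meet in segments. No other new shadows meet. We are free to choose the parity of the number of geodesics along each arc. This defines $\cL$.

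\emph{The group.} For $p\in P$ define a compact set $I_p\subset\HH$ as follows. If $p$ is the vertex of a star, $I_p$ is the part of its shadows with $|z|\le1$. Otherwise it is the segment in which the two shadows meet. These sets are disjoint, and the interior of every shadow remains connected when they are removed. Hence each $L\in\cL$ has a well defined meridian $x_L$, descending in the $\rho$-direction outside the $I_p$.

For an open set $V\subset\HH$ let $\B_V$ consist of the points of $\B\setminus\bigcup L$ which lie over $V$ or have $\rho>2$. It is connected. Suppose that $V$ misses all $I_p$. The points below the geodesics form disjoint two-sided hypersurfaces in $\B_V$, whose complement is contractible, as one sees by increasing $\rho$. So $\pi_1(\B_V)$ is free, with one meridian for each component of the intersection of $V$ with the interior of a shadow.

Apply van Kampen's theorem to the cover of $\HH$ by $\HH\setminus\bigcup I_p$ and small disjoint neighbourhoods of the $I_p$. Apply it also, for each $p$, to the geodesics through $p$ alone, with the same neighbourhood of $I_p$. Comparing the results, we find that $\pi_1(\B\setminus\bigcup L)$ is the free product of the groups $\pi_1(\B\setminus\bigcup_{L\ni p}L)$, with the different copies of each $x_L$ identified. Adding the exceptional curve over $p$ kills its meridian. So $\pi_1(\B(\cL))$ is generated by the $x_L$, with one relation \eqref{star} for each $p\in P$.

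Along a wire these relations say that consecutive meridians are inverse to each other. Choose the parities so that the meridians at the two ends become equal if their labels are equal, and inverse otherwise. Eliminating the wires leaves the given presentation of $G$. The vertex of the star $ss^{-1}$ is the required double point.
\end{proof}

Now let $\B$ be the ball defined by the Hermitian form $|z_1|^2+|z_2|^2-\sqrt2\,|z_3|^2$ over $\mathbb F=\Q(i,\sqrt2)$. Let $\Gamma(m)$, $m\ge3$, be the principal congruence subgroup of level $m$ in its integral unitary group. The Galois conjugate form is definite, so $\Gamma(m)$ is a torsion-free cocompact lattice \cite{BH}, and $X=\B/\Gamma(m)$ is a smooth projective surface.

\begin{lem}\label{lattice}
Let $\cL$ be a configuration defined over $\mathbb F$. Let $\bar S$ be the blow-up of $X$ at the image of $P$, and let $D$ be the strict transform of the image of $\bigcup L$. For large $m$, the set $D$ is an algebraic curve, and there is an injection $\pi_1(\B(\cL))\to\pi_1(\bar S\setminus D)$ which preserves meridians.
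\end{lem}

\begin{proof}
Choose a closed metric ball $K\subset\B$ whose interior contains $P$ and meets every $L\in\cL$. The part $K'$ of $\B(\cL)$ over $K$ is a deformation retract of $\B(\cL)$.

For each $L$ fix a point $o_L\in L$, and let $d_L(b)$ be the distance from $o_L$ to the orthogonal projection of $b\in\B$ on $L$. This function is $1$-Lipschitz. If $L=\{z_2=0\}$ in the unit ball and $o_L=0$, the projection is $(z_1,z_2)\mapsto z_1$. So the closures of the sets $\{d_L\ge r\}$ shrink to the circle $\partial L$ as $r\to\infty$. Fix $r$ so large that the sets $\{d_L\ge r-1\}$ are pairwise disjoint, and each misses $K$ and the other geodesics.

For large $m$ the group $\Gamma=\Gamma(m)$ satisfies, for all $L\in\cL$:
\begin{enumerate}
\item[(a)] if $\gamma\in\Gamma$ and $\gamma L$ meets $K$, then $\gamma L=L$;
\item[(b)] every $\gamma\ne1$ in $\Gamma$ moves $o_L$ by more than $2r+2$.
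\end{enumerate}
To see this, write $L=e^\perp$ with $e$ integral. The integral vectors $e'$ of the same norm for which $e'^\perp$ meets a given compact set are bounded in all complex embeddings, hence finite in number. Since $\gamma e\equiv e\pmod m$, we get (a). Similarly only finitely many integral matrices violate (b). We also see that $\Gamma L$ is locally finite. Hence, if $\Gamma_L$ is the stabilizer of $L$, the curve $C_L=L/\Gamma_L$ is compact, and $D$ is algebraic.

The orthogonal projection makes $\B/\Gamma_L$ a disc bundle over $C_L$. By (b), the disc of radius $r+1$ about $o_L$ embeds in $C_L$. Let $N_L$ be the part of the bundle over the complement of the open disc of radius $r$. Put $\Omega=\bigcap_L\{d_L\le r\}\subset\B$, and form a manifold $N$ by gluing each $N_L$ to $\Omega$ along $\{d_L=r\}$. It comes with a local isometry $N\to X$. A ball of radius $1/2$ in $N$ lies in one of the sets $\Omega\cup N_L$, which is a closed subset of the complete manifold $\B/\Gamma_L$. So $N$ is complete, and $N\to X$ is a covering.

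The curves $C_L$ are embedded in $N$ and meet only at $P$. They contain no other point lying over the image of $P$ in $X$. Indeed, if $\gamma p\in L$ with $p\in P$, then $\gamma\in\Gamma_L$ by (a). Let $N'$ be the blow-up of $N$ at $P$ with the strict transforms of the $C_L$ removed, and let $S_N$ be the covering of $S=\bar S\setminus D$ induced by $N$. By (a), $K'$ is a subset of $S_N$. Contracting the exceptional curves which do not lie over $P$ gives a map $S_N\to N'$ extending the inclusion of $K'$. Since $\pi_1(S_N)$ is a subgroup of $\pi_1(S)$, it suffices to prove that $\pi_1(K')\to\pi_1(N')$ is injective.

The part of $N'$ over $\Omega$ deformation retracts to $K'$. The part over $N_L$ has fundamental group $F_{2g}\times\langle\mu\rangle$, where $g\ge2$ is the genus of $C_L$ and $\mu$ is a meridian. It is attached along a thickened torus, whose group is generated by $\mu$ and $\kappa=\prod[a_i,b_i]$. A parallel copy of the strict transform of the disc $L\cap\Omega$ shows that $\kappa=\mu^e$ in $\pi_1(K')$ for some integer $e$. Let $n$ be the order of $\mu$ in $\pi_1(K')$, with $n=0$ if the order is infinite. In the group
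$$\big\langle a_i,b_i,\mu \ \big|\ \mu\text{ central},\ \textstyle\prod[a_i,b_i]=\mu^e,\ \mu^n=1\big\rangle,$$
which is a central extension of $\pi_1(C_L)$ by $\Z/n$, the element $\mu$ has the same order. Attaching the part over $N_L$ therefore amounts to a free product with this group, amalgamated over the common subgroup $\langle\mu\rangle$. Doing this for one $L$ at a time proves injectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seed}]
The field $\mathbb F$ is dense in $\C$. Move the vertices of the stars, and then the geodesics, slightly so that they are defined over $\mathbb F$. During this motion the strict transforms remain disjoint properly embedded discs in the blown-up closed ball, so the topology of $\B(\cL)$ does not change. Apply Lemma \ref{lattice}, and let $E$ be the exceptional curve over the double point of Lemma \ref{circuit}. A generator of $\pi_1(E^*)$ is a meridian of the geodesic corresponding to $s$. This gives the required marked surface over $\C$.

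It remains to make the construction effective. We find $\cL$ by running through all configurations over $\mathbb F$ and searching for an isomorphism as in Lemma \ref{circuit}. The conditions on $K$ and $r$ are semialgebraic, and $m$ is found by listing lattice points in known bounded sets. Fix an $\mathbb F$-rational point $o\in\B$, and enumerate elements $\gamma\in\Gamma$ until the inequalities $d(b,o)\le d(b,\gamma o)$ cut out a compact set. Take an open ball $K_1$ containing this set and $K$. Its translates cover $\B$, and we can list the finitely many $\gamma$ with $\gamma K_1\cap K_1\neq\emptyset$. Since $L$ is connected, all translates of $L$ which meet $K_1$ are reached from $L$, through such translates, by repeatedly applying these elements.

We thus obtain a finite semialgebraic atlas of $(\bar S,D,E)$. A semialgebraic partition of unity turns it into a compact semialgebraic model, from which we compute a presentation of $\pi_1(S)$ and a word for $\tau$. Finally, enumerate all marked surfaces over $\Qb$ and search for one with an isomorphic pair $(\pi_1(S),\tau)$. The search ends, because our marked surface belongs to a topologically locally trivial algebraic family over a connected base defined over $\Qb$.
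\end{proof}

\section{On the Space of Polynomial Maps}

Fix a marked surface over $\Qb$ and a projective embedding of $\bar S$. Let $W=H^0(\bar S,\mathcal O(8))^{\oplus2}$. The $2$-jets of an element $u\in W$ at any three points can be prescribed independently. For $p\in\bar S$ put $W_p=\{u:u(p)=0\}$. Let $\cW\to S$ be the vector bundle with fibers $W_p$.

A zero $a$ of $u$ is \emph{special} if $a\in D$ or $\det du(a)=0$. The elements with a special zero form a conical hypersurface $H\subset W$, the union of the discriminant and the resultants of the components of $D$. Let $F$ be its reduced homogeneous equation, and put
$$U=W\setminus H,\qquad \hat U=\{(u,p)\in\cW:u\in U\}.$$
Then $\hat U\to U$ is a finite unramified covering.

The bundle with fibers $W_z$ over $E\setminus\{\infty\}=\C$ is algebraically trivial. Fix a polynomial map $\iota:\C\times\C^N\to W$ such that each $\iota(z,\cdot)$ is a linear isomorphism onto $W_z$. Fix also an integer $k\ge\max(14,\deg\iota)$.

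\begin{defn}
Let $\cV\to S$ be the vector bundle whose fiber $\cV_p$ consists of the polynomial maps $\phi:\C\to W$ of degree at most $k$ with
$$\phi(0)\in W_1,\qquad \phi(1)\in W_p .$$
Here $W_1$ refers to the point $1\in E^*$. Let $\cV^\circ\subset\cV$ be the set of pairs $(\phi,p)$ such that $F\circ\phi$ has $k\deg F$ distinct roots, none equal to $0$ or $1$. We denote by $Z(\phi)\subset\C$ the set consisting of these roots together with $0$ and $1$.
\end{defn}

\begin{thm}\label{lift}
The map $\pi_1(\cV^\circ)\to\pi_1(S)$ is onto. Let $\nu$ be a loop in $\cV^\circ$, based over $E^*$, whose image in $\pi_1(S)$ is $\tau^j$. Then $\nu$ is homotopic to a loop which lies over $E^*$ and has winding number $j$ in $E^*$.
\end{thm}

Nori's lemma concerns a general fiber. To use the fibers over $E^*$ we need two lemmas.

\begin{lem}\label{trans1}
Let $p\in S$. Then $W_p\not\subset H$, and every $u\in W_p\cap H$ outside a subset of codimension two in $W_p$ has the following properties: $H$ is smooth at $u$, and the reduced preimage of $H$ in $\cW$ is smooth and transverse to $W_p$ at $(u,p)$.
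\end{lem}

\begin{proof}
Call a special zero \emph{simple} if it is a zero of length two in $S$, or a zero of length one at a smooth point of $D$. We count conditions on jets. A degenerate zero at $a\ne p$ imposes three conditions, and $a$ has two parameters. A zero on $D$ imposes two conditions, with one parameter. A degenerate zero at $p$ imposes one condition on $W_p$. In each case a non-simple special zero costs one more condition or has one parameter fewer. Conditions at different points are independent. So $W_p\not\subset H$, and outside codimension two an element $u\in W_p\cap H$ has exactly one special zero $a$, which is simple.

At such a point $H$ is smooth, with tangent hyperplane $\{\dot u:\theta(\dot u(a))=0\}$. Here $\theta\ne0$ is a linear form vanishing on the image of $du(a)$ if $a\in S$, and on $du(T_aD)$ if $a\in D$. If $a\ne p$, this hyperplane does not contain $W_p$, and we are done. If $a=p$, then near $(u,p)$ the preimage of $H$ is the set of $(u',p')\in\cW$ with $\det du'(p')=0$. This function has nonzero differential along $W_p$, because $du(p)$ has rank one.
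\end{proof}

\begin{lem}\label{trans2}
Give the hypersurface $\cB=\cV\setminus\cV^\circ$ its reduced structure. Then its scheme-theoretic intersection with every fiber $\cV_p$ is a reduced hypersurface in $\cV_p$.
\end{lem}

\begin{proof}
Regard $\phi$ as a binary form of degree $k$, so that $\phi(\infty)$ is its leading coefficient. Since $k\ge14$, the $2$-jets of $\phi\in\cV_p$ at $0,1,\infty$ and any two further points are independent. They are restricted only by the two conditions defining $\cV_p$. The set $\cB$ is the union of four loci:
$$\phi(0)\in H,\qquad\phi(\infty)\in H,\qquad\phi(1)\in H,\qquad F\circ\phi\text{ has a multiple root in }\PP^1 .$$
A multiple root at $t$ means that the $1$-jet of $\phi$ at $t$ lies in
$$J=\{(u,u'):F(u)=dF_u(u')=0\}.$$
This set has pure codimension two in $W\times W$. Its components are the closures of the tangent bundles of the components of $H\setminus\Sing H$, and the products with $W$ of the components of $\Sing H$ of codimension two in $W$. By Lemma \ref{trans1}, a multiple root at $0$, $1$ or $\infty$ occurs in codimension at least two in $\cV_p$. By independence of jets, so do two multiple roots, and so do any two of the four conditions together. In particular $\cV_p\not\subset\cB$.

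It remains to show that each locus is smooth and transverse to $\cV_p$ at the general points of its intersection with $\cV_p$. The first two are preimages of fixed hypersurfaces under maps which are linear and surjective on every fiber. For the third use Lemma \ref{trans1}.

At a general point of the fourth there is a unique multiple root $t\notin\{0,1,\infty\}$. The $1$-jet there is a smooth point of $J_{\rm red}$, and $(\phi'(t),\phi''(t))$ is not tangent to $J_{\rm red}$. The last assertion holds for general $\phi''(t)$ on components of the first kind, and for general $\phi'(t)$ on those of the second. We can therefore eliminate $t$ from the two local equations of $J_{\rm red}$. The result is a local equation of the locus, whose differential is a nonzero linear form in the $1$-jet of $\dot\phi$ at $t$. Such a form does not vanish on $\cV_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
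Theorem \ref{classical}(2) applies to $\cV^\circ\to S$. It gives surjectivity, and shows that the kernel comes from a general fiber.

Let $p\in E^*$ lie under the base point, and trivialize $\cV$ near $p$. The reduced equation of $\cB$ is homogeneous along the fibers, say of degree $e$. By Lemma \ref{trans2} some line $\Lambda\subset\cV_p$ meets $\cB$ in $e$ distinct points. The same is then true of $\Lambda$ in all nearby fibers, and these punctured lines form a trivial family. By Theorem \ref{classical}(1), every loop in a nearby general fiber of $\cV^\circ$ can be pushed into $\Lambda$, and from there into the fiber over $p$. So the kernel also comes from the fiber over $p$.

The part of $\cV^\circ$ over $E^*$ is a dense Zariski open subset of a vector bundle. It therefore contains a loop $\nu'$ of winding number $j$. Then $\nu\nu'^{-1}$ lies in the kernel, and is homotopic to a loop in the fiber over $p$.
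\end{proof}

\section{The Curves $C^\pm(\lambda)$}

We first construct the moving part. Let
$$\cP_0=\{(\phi,\xi):\xi\in\C^*,\ (\phi,\xi^2)\in\cV^\circ\}.$$
This smooth irreducible variety is a double covering of the part of $\cV^\circ$ over $E^*$. For $(\phi,\xi)\in\cP_0$ write $\phi(0)=\iota(1,v_0)$ and $\phi(1)=\iota(\xi^2,v_1)$, and put
\begin{gather*}
z(x)=1+(\xi^2-1)x,\qquad \chi(x)=\iota\big(z(x),\,(1-x)v_0+xv_1\big),\\
\Phi(x,y)=\phi(x)+y\,\frac{\chi(x)-\phi(x)}{x(x-1)} .
\end{gather*}
Since $\chi$ and $\phi$ agree at $0$ and $1$, the map $\Phi:\C^2\to W$ is polynomial, of degree $k$. For a further parameter $c\in\C^*$ put $q(x,y)=z(x)+c\,(y-x(x-1))$. Define four curves by
$$\begin{array}{ll}
A:\ F(\Phi(x,y))=0,\qquad & T:\ y=x(x-1),\\[2pt]
Q:\ q(x,y)=0, & M:\ q(x,y)=(1+(\xi-1)x)^2 .
\end{array}$$
Only $M$ depends on the sign of $\xi$. For general parameters $T$, $Q$ and $M$ are distinct parabolas, and $T\cap\ell=M\cap\ell=\{0,1\}$. We record three properties.
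\begin{enumerate}
\item[(P1)] $A$ has degree $k\deg F$, and meets $\ell$ in the $k\deg F$ points of $Z(\phi)\setminus\{0,1\}$. So every path in $\C^2\setminus A$ with ends on $\ell$ is homotopic into $\ell$, by Theorem \ref{classical}(1).
\item[(P2)] On $T$ we have $\Phi=\chi$ and $q=z$. So the map $\Phi:\C^2\setminus A\to U$ lifts over $T\setminus A$ to the map $(\chi(x),z(x))$ into $\hat U$, which lies over $E^*$.
\item[(P3)] The function $q$ induces an isomorphism $\pi_1(\C^2\setminus Q)\cong\Z$. Along any path in $M\setminus Q$ from $0$ to $1$, the branch of $\sqrt q$ which starts at the value $1$ ends at the value $\xi$.
\end{enumerate}

Next we make the components recognizable. To \emph{tag} a component with a number $n$ is to choose two general points on it and add $n$ general lines through each of them. Let $n_0=\deg A+8$. In the curve $A\cup T\cup Q\cup M\cup\ell\cup\ell_\infty$, which has degree $n_0$, tag the last five components with $n_0+1,\dots,n_0+5$. Then apply a projective transformation fixing $\ell$ pointwise. Such transformations act transitively on $\PP^2\setminus\ell$. We call the resulting curve $Y$, and write $Y'$ for the union of its components other than $\ell$.

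The number $c$, the tags and the transformation are parametrized by a smooth irreducible rational variety $\cP_1$. There is a dense Zariski open set $\cP\subset\cP_0\times\cP_1$ over which the following hold:
\begin{itemize}
\item $Y$ is reduced and $O$ is admissible for it;
\item the critical points of $Y$ vary without collisions;
\item all branches of $Y'$ which meet $\ell$ are smooth and transverse to $\ell$;
\item the added lines create only nodes apart from the tag points, and the two points of a tag lie on just one common component.
\end{itemize}

Choose a general point $(\phi,\xi)\in\cP_0(\Qb)$, and put $Z=Z(\phi)$. We require that the barycenter of $Z\setminus\{0,1\}$ be neither real nor of real part $1/2$. This is possible because the barycenter is a nonconstant holomorphic function on $\cP_0$, as one sees by varying the coefficient of $x^{k-1}$ in $\phi$.

We now construct the rigid part. Take a polynomial $g$ for $Z$ as in Theorem \ref{classical}(3), and put
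$$R_0=\{y+g(x)=0\}\cup\{y+g(x)=1\}\cup\ell_\infty .$$
The points of $Z\cup\{\infty\}$ are smooth points of $R_0$, and no point of $R_0\cup\ell$ has more than three branches.

\begin{lem}\label{rigid}
Let $h$ be a homeomorphism of $\PP^2$ which preserves $\ell$, each component of $R_0$, and the sets $Z$ and $\{0,1\}$. Then $h|_\ell$ is isotopic to the identity relative to $Z\cup\{\infty\}$.
\end{lem}

\begin{proof}
The function $y+g(x)$ is a homotopy equivalence $\PP^2\setminus R_0\to\C\setminus\{0,1\}$. In homology $h$ preserves each of the three meridians up to sign, so it acts as $\pm1$. By Nielsen's theorem $\operatorname{Out}(F_2)=GL_2(\Z)$. Hence on $\ell\setminus R_0$ the map $g\circ h$ is homotopic to $g$ or to $\bar g$.

The map $g:\ell\setminus R_0\to\C\setminus\{0,1\}$ is a finite covering. Lifting the homotopy, we deform $h$ on $\ell\setminus R_0$ to a map $\sigma$ with $g\circ\sigma=g$ or $\bar g$. So $\sigma$ extends to a holomorphic or antiholomorphic automorphism of $\ell$, and it permutes the punctures as $h$ does. It fixes $\infty$ and preserves $\{0,1\}$, so it is one of $x$, $\bar x$, $1-x$, $1-\bar x$. It also fixes the barycenter of $Z\setminus\{0,1\}$, so it is the identity. Finally, homotopic homeomorphisms of a sphere with at least three punctures are isotopic.
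\end{proof}

Tag the components of $R_0$ with $n_0+6$, $n_0+7$, $n_0+8$, apply a general projective transformation fixing $\ell$ pointwise, and call the result $R$. Then $O$ is admissible for $R\cup\ell$, and the fibers over $Z\cup\{\infty\}$ are transverse to $R$. Let $\Sigma$ be the set of critical values of $R\cup\ell$ outside $Z\cup\{\infty\}$.

Lastly choose a general point of $\cP_1(\Qb)$. Together with $(\phi,\pm\xi)$ it gives two curves $Y^\pm$ of the family $\cP$. The points of $Y'\cap\ell$ outside $Z\cup\{\infty\}$ lie on $Q$ or on added lines, and all of them move with the point of $\cP_1$. So we may assume that $(Y^\pm)'$ misses $\Sigma$.

By a \emph{diffeomorphism} we shall mean a compactly supported $C^1$ diffeomorphism of $\C$. For a diffeomorphism $f$ and a number $\eps\ne0$, the map $(x,y)\mapsto(f(x),\eps y)$ extends to a homeomorphism of $\PP^2$. Let $R_{f,\eps}$ be the image of $R$.

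\begin{lem}\label{glue}
Let $Y_t$, $0\le t\le1$, be a path in $\cP$, and let $Z_t=Z(\phi_t)$ be the corresponding sets. Let $f_t$ be an isotopy of diffeomorphisms with $f_t(Z)=Z_t$, such that $f_t(\Sigma)$ misses $Y_t'$ for $t=0,1$. Then for small $\eps>0$ the curves $Y_t\cup R_{f_t,\eps}$, $t=0,1$, have the same type, which does not depend on $\eps$. In each of them $Y'_t$ meets $R_{f_t,\eps}$ only at $Z_t\cup\{\infty\}$ and at transverse double points.
\end{lem}

\begin{proof}
The sets $f_t(\Sigma)$ and $(Y'_t\cap\C)\setminus Z_t$ sweep out arcs in the $3$-manifold $\C\times[0,1]$. After perturbing $f_t$ away from $Z$ and from $t=0,1$, we may assume that they are disjoint for all $t$.

Let $a\in Y_t'\cap\ell$, and use a local coordinate and trivialization if $a=\infty$. Over a neighbourhood of $a$ the curve $R_{f_t,\eps}$ consists of disjoint $C^1$ graphs $y=\eps r(x)$. Exactly one of the functions $r$ vanishes at $a$ if $a\in Z_t\cup\{\infty\}$, and none does otherwise. Each branch of $Y'_t$ at $a$ is a graph $x=b(y)$. For small $\eps$, uniformly in $t$, the map $x\mapsto b(\eps r(x))$ is a contraction near $a$. So each such pair of branches has exactly one common point, which is a transverse intersection and varies continuously. This point is $a$ if $r(a)=0$. Otherwise it lies on no third branch.

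There are no other intersections of $Y'_t$ with $R_{f_t,\eps}$, because $R_{f_t,\eps}$ tends to $\ell$ as $\eps\to0$. The critical points of the union are therefore these double points, the critical points of $Y_t$, and those of $\ell\cup R_{f_t,\eps}$. The last two sets have exactly $Z_t\cup\{\infty\}$ in common. Now apply Lemma \ref{constant}, in $t$ and in $\eps$.
\end{proof}

\begin{defn}\label{curves}
Let $\lambda=(\phi_t,p_t)$ be a loop in $\cV^\circ$ based at $(\phi,\xi^2)$. Choose an isotopy $f_t$ with $f_0=\mathrm{id}$ and $f_t(Z)=Z(\phi_t)$, and put $f=f_1$. After an isotopy relative to $Z$ we may assume that $f(\Sigma)$ misses $(Y^\pm)'$, and that $f^{-1}$ is a translation near each finite point of $f(\Sigma)\cup((Y^\pm)'\cap\ell)$. For small $\eps>0$ define
$$C^\pm(\lambda)=Y^\pm\cup R_{f,\eps}.$$
For the constant loop $\mathbf 1$ we take $f=\mathrm{id}$.
\end{defn}

These are Hurwitz curves, all of the same degree. By Lemma \ref{glue} their types do not depend on the choice of $f$ and $\eps$. The two curves $C^\pm(\mathbf 1)$ are algebraic, and $O$ is admissible for them. We write $\bar\lambda$ for the image of $\lambda$ in $\pi_1(S)$, and compose paths from left to right.

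\begin{thm}\label{equiv}
For two loops $\lambda,\lambda'$ and a given choice of the sign $\pm$, the following are equivalent.
\begin{enumerate}
\item $\bar\lambda^{-1}\bar\lambda'=\tau^j$ for some integer $j$ with $(-1)^j=\pm1$.
\item $C^+(\lambda)$ and $C^\pm(\lambda')$ have the same type.
\item Some homeomorphism of $\PP^2$ takes $C^+(\lambda)$ to $C^\pm(\lambda')$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $f,f'$ be the diffeomorphisms used for $\lambda,\lambda'$, and put $\nu=\lambda^{-1}\lambda'$. For every loop $(\phi_t,p_t)$ homotopic to $\nu$, isotopy extension gives diffeomorphisms $\psi_t$ with
\begin{equation}\label{psi}
\psi_0=\mathrm{id},\qquad\psi_t(Z)=Z(\phi_t),\qquad\psi_1=f'\circ f^{-1}.
\end{equation}
They necessarily fix $0$ and $1$.

$(1)\Rightarrow(2)$. By Theorem \ref{lift}, $\nu$ is homotopic to a loop over $E^*$ with winding number $j$. This loop lifts to a path in $\cP_0$ from $(\phi,\xi)$ to $(\phi,\pm\xi)$. Regard it as a path in $\cP_0\times\cP_1$, and push it, with fixed ends, into the dense Zariski open set $\cP$. We obtain a path from $Y^+$ to $Y^\pm$. Take $\psi_t$ as in \eqref{psi}, and apply Lemma \ref{glue} to the isotopy $\psi_t\circ f$, which runs from $f$ to $f'$.

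$(2)\Rightarrow(3)$ is Theorem \ref{isotopy}.

$(3)\Rightarrow(1)$. Let $h$ be the homeomorphism. It preserves the number of branches at each point, and takes components to components. The tag points are the only points with more than $n_0$ branches, and the tags have different numbers. So $h$ takes each tagged component to the one with the same name, and added lines to added lines. Hence it takes $A$ to $A$. In particular it preserves $\ell$, $Z$, and $T\cap\ell=\{0,1\}$.

Compose $h$ on both sides with the homeomorphisms used to place $R_0$ in the two curves. Lemma \ref{rigid} then shows that $f'^{-1}\circ h|_\ell\circ f$ is isotopic to the identity relative to $Z\cup\{\infty\}$. So $h|_\ell$ is isotopic to $\psi_1$ relative to $Z\cup\{\infty\}$.

Now undo the projective transformation used to place $Y^\pm$, which is the identity on $\ell$. Then $h$ becomes a homeomorphism of $\C^2$. It fixes the points $0,1\in\ell$, preserves $A$, $T$ and $Q$, and takes the parabola $M$ belonging to $\xi$ to the one belonging to $\pm\xi$.

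Choose a path $\alpha$ from $0$ to $1$ in the affine curve $T\setminus A$. By (P2) both $\alpha$ and $h\alpha$ avoid $Q$. Let $j$ be the winding number of $q=z$ along the loop $\alpha^{-1}\cdot h\alpha$. Close up $\alpha$ by a path in $M\setminus Q$. Since $h$ preserves parity in $\pi_1(\C^2\setminus Q)=\Z$, property (P3) shows that the end values of $\sqrt q$ along $\alpha$ and $h\alpha$ have ratio $\pm1$, with the given sign. Thus $(-1)^j=\pm1$.

Write $\nu=(\phi_t,p_t)$, and let $\gamma_0$ and $\gamma_1$ be the loops $\phi_t(0)$ and $\phi_t(1)$ in $U$. By (P1), $\alpha$ is homotopic in $\C^2\setminus A$ to a path $\beta$ in $\ell$. The paths $\phi_t(\psi_t\beta)$ stay in $U$, and their ends trace $\gamma_0$ and $\gamma_1$. So in $U$, with fixed ends,
$$\Phi(h\alpha)\simeq\phi(h\beta)\simeq\phi(\psi_1\beta)\simeq\gamma_0^{-1}\cdot\phi(\beta)\cdot\gamma_1\simeq\gamma_0^{-1}\cdot\Phi(\alpha)\cdot\gamma_1 .$$
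Lift the first and the last path to the covering $\hat U$, starting at $(\phi(0),1)$. The loops $\gamma_0$ and $\gamma_1$ lift to the loops $(\phi_t(0),1)$ and $(\phi_t(1),p_t)$, and the other pieces lift as in (P2). The two lifts are homotopic. Projecting them to $S$ gives $z(h\alpha)\simeq z(\alpha)\cdot\bar\nu$. Therefore $\bar\nu=\tau^j$.
\end{proof}

\section{The Main Results}

\begin{thm}\label{main}
Let $G_0$ be a finitely presented group. There is an algorithm which assigns to each word $a$ in its generators two reduced, Galois conjugate curves $C_a^+,C_a^-\subset\PP^2$, defined over $\Qb$, for which the following are equivalent.
\begin{enumerate}
\item $a=1$ in $G_0$.
\item $C_a^+$ and $C_a^-$ have the same braid monodromy type.
\item $C_a^+$ and $C_a^-$ are ambient isotopic.
\item The pairs $(\PP^2,C_a^+)$ and $(\PP^2,C_a^-)$ are homeomorphic.
\end{enumerate}
Consequently each of the relations \textup{(2)}, \textup{(3)}, \textup{(4)} is undecidable for algebraic plane curves, whether they are given by equations or by braid monodromy factorizations.
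\end{thm}

\begin{proof}
Add to the presentation of $G_0$ two generators $s,t$ and the relation $s=ata^{-1}t^{-1}$. The resulting group is $G=G_0*\langle t\rangle$. In it $s$ is trivial if $a=1$, and has infinite order otherwise. Theorem \ref{seed} produces a marked surface in which the same holds for $\tau$. So $a=1$ if and only if some odd power of $\tau$ is trivial. By Theorem \ref{equiv} with $\lambda=\lambda'=\mathbf 1$, and by Theorem \ref{isotopy}, the four conditions are equivalent for the algebraic curves $C^\pm(\mathbf 1)$.

We check that such curves can be computed. The polynomials $F$, $\iota$ and $g$ are computable. The general choices in Section 4 are made in computable dense open sets, so they can be made by search. There remains the choice of $\eps$. The bound in Lemma \ref{glue} depends on a path which we do not know, but we do not need this bound. The curves $Y^\pm\cup R_{\mathrm{id},\eps}$ form two algebraic families in $\eps\in\C$. Outside a computable finite set of values, they are reduced, $O$ is admissible, and the critical points vary without collisions. The complement of this finite set is connected. By Lemma \ref{constant}, any rational $\eps$ in it gives curves $C_a^\pm$ of the same types as $C^\pm(\mathbf 1)$, and hence isotopic to them.

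To make the curves conjugate, take a number field containing $i$ over which the marked surface, $F$ and $\iota$ are defined. Choose $\phi$, $\xi^2$ and all other parameters over this field, with $\xi^2$ not a square in it. Such choices are dense. The automorphism $\xi\mapsto-\xi$ of the quadratic extension then exchanges $C_a^+$ and $C_a^-$.

For the last assertion take $G_0$ with unsolvable word problem \cite{Nov,Boo}, and recall that a factorization can be computed from an equation.
\end{proof}

\begin{cor}\hfill
\begin{enumerate}
\item There are infinitely many pairs of algebraic plane curves with the same BMT which are not connected by an equisingular deformation, even after one of them is replaced by its complex conjugate.
\item No computable function of the length of two braid monodromy factorizations of algebraic curves bounds the number of Hurwitz moves and conjugations by generators needed to connect them, when they have the same type.
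\end{enumerate}
\end{cor}

\begin{proof}
(1) The equisingular families of a given degree are the connected components of finitely many computable semialgebraic sets. So deformation equivalence up to complex conjugation is decidable. It implies that the pairs are homeomorphic. If it held for all but finitely many of the pairs $C_a^\pm$ with $a=1$, we could solve the word problem in $G_0$.

(2) Such a bound would decide the BMT problem by a finite search.
\end{proof}

In a fixed degree there are only finitely many algebraic types, so the degrees in Theorem \ref{main} are necessarily unbounded. The next theorem shows that these finitely many types nevertheless cannot be recognized among all factorizations.

\begin{thm}\label{main2}
There are an integer $n$ and a reduced algebraic plane curve $C$ of degree $n$ such that no algorithm decides either of the following questions about a factorization of $\Delta^2\in B_n$, even if it is known to come from a Hurwitz curve.
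\begin{enumerate}
\item Is it a braid monodromy factorization of $C$?
\item Is it a braid monodromy factorization of some algebraic curve?
\end{enumerate}
\end{thm}

\begin{proof}
Let $G$ be a finitely presented group with unsolvable word problem, and add a generator $s$ with the relation $s=1$. Theorem \ref{seed} gives a marked surface with $G\subset\pi_1(S)$ and $\tau=1$. Make the choices of Section 4 once and for all, and put $C=C^+(\mathbf 1)$. Using Theorem \ref{lift}, fix loops in $\cV^\circ$ lifting the generators of $G$. A word $a$ then determines a loop $\lambda_a$ with $\bar\lambda_a=a$.

A factorization $u_a$ of the Hurwitz curve $C^+(\lambda_a)$ can be computed from $a$. Indeed, the braid traced by $Z$ along $\lambda_a$ is a known product of fixed braids. A semialgebraic $C^1$ diffeomorphism $f$ which represents it and is as in Definition \ref{curves} can be found by search. The curves $Y^+\cup R_{f,\eps}$ are then semialgebraic, and cylindrical decomposition gives an interval $0<\eps\le\eps_0$ on which their critical points vary continuously without collisions. We take the braid monodromy at $\eps_0$.

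By Theorem \ref{equiv}, $u_a$ and $u_b$ have the same type if and only if $a=b$ in $G$. This proves (1).

Since only finitely many types of degree $n$ are algebraic, the elements $a\in G$ for which $u_a$ is algebraic form a finite set $\{a_1=1,a_2,\dots,a_r\}$. Suppose that (2) were decidable, and let $a$ be a word. If $u_a$ is not algebraic, then $a\ne1$. If it is algebraic, we enumerate consequences of the relations until we find the index $i$ with $a=a_i$. This solves the word problem in $G$, a contradiction.
\end{proof}

\begin{rem}
The construction uses triple points and tangencies to tie the two parts of the curve together and to make one of them rigid. We do not know whether Theorem \ref{main} remains true for irreducible curves with only nodes and cusps, or for branch curves of generic projections.
\end{rem}

\end{document}
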